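\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\dbar}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Rigidity of projective special K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the rigidity theorems of Calabi--Vesentini and Weil from locally symmetric spaces to compact projective special K\"ahler manifolds of complex dimension $n\ge 6$. Apart from ball quotients and one family of locally symmetric products, such a manifold and its symplectic monodromy representation are both rigid and defined over number fields. Apart from the products, there are only finitely many of bounded volume. The proof rests on the sharp estimate $Ric\le -2g$ for complete manifolds, and on the fact that a compact complex manifold of dimension at least three carries only finitely many projective special K\"ahler metrics. Finally, we treat quasi-projective special K\"ahler manifolds which need not be complete. If the cubic form satisfies a syzygy condition at a single point, as the general cubic in $n\ge5$ variables does, then the monodromy is cohomologically rigid and is defined over a ring of algebraic integers.
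\end{abstract}

\tableofcontents

\section{Introduction}

Projective special K\"ahler manifolds are the scalar manifolds of vector multiplets in $N=2$ supergravity and the input of the supergravity c-map. Moduli spaces of Calabi--Yau threefolds are the best known examples, see \cite{F,ACD}. In \cite{M} these manifolds are characterized by equations for a K\"ahler metric, a circle bundle and a cubic form, and in \cite{CH} the characterization is extended to projective special complex manifolds. Locally the equations are very flexible, since a solution is given by an arbitrary holomorphic prepotential. Complete solutions still occur in continuous families \cite{CHM,CDS}, and so do compact solutions of complex dimension one \cite{HX}.

This leads to the problem of how many global solutions there are in higher dimension, and whether they are necessarily of an arithmetic nature. The second question is central in \cite{Ce}, where arithmetic properties of the monodromy are proposed as conditions for a special geometry to come from quantum gravity. For locally symmetric spaces, the answers are the rigidity theorems of Calabi--Vesentini \cite{CV} and Weil \cite{We} and the finiteness theorem of Wang \cite{Wa}.

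We show that all three hold in special geometry without any assumption of symmetry. Let $X$ be a compact projective special K\"ahler manifold of complex dimension $n\ge6$ which is covered neither by the ball nor by the product of a disc with a domain of type IV. Theorem \ref{main} states that $H^1(X,T_X)=0$ and that the monodromy $\pi_1(X)\to\Sp(2n+2,\R)$ is locally rigid, even inside $\Sp(2n+2,\C)$. Hence both are defined over number fields. If $b_1(X)=0$, the monodromy is defined over a ring of algebraic integers. The two excluded classes do have deformations (Remark \ref{limits}). The finiteness theorem is Corollary \ref{wang}.

The proof has two independent parts. The first concerns curvature. The Ricci curvature of a projective special K\"ahler metric has no sign in general, and \cite{M,CH} give only lower bounds. Lu applied the maximum principle to the norm of the cubic form and proved that it is bounded when the metric is complete \cite{L1,L2}. We apply his method to the largest eigenvalue of the Ricci tensor. With the normalization $Ric=-(n+1)g$ for the ball, we obtain $Ric\le -g$ for $n\ge2$ and $Ric\le-2g$ for $n\ge6$, together with a splitting in the case of equality (Theorem \ref{ricci}). The constant $-2$ is exactly the one needed in the argument of \cite{CV}.

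The second part has no counterpart in the locally symmetric theory. It excludes deformations of the cubic form on a fixed complex manifold of dimension $n\ge3$ (Theorem \ref{fixed}). We show that such a deformation would have to move a divisor along which the cubic form degenerates, and then that this divisor has negative normal bundle.

Moduli spaces of Calabi--Yau threefolds are usually neither compact nor complete. In the last section we therefore consider quasi-projective manifolds and replace the curvature estimate by an algebraic condition on the cubic form at one point. Under this condition a real special geometry is cohomologically rigid, and hence integral by \cite{EG,KP} (Theorem \ref{qp}). The argument there adapts the method of Green \cite{G} and Nori \cite{N} to the adjoint local system. The rigidity theorems for period maps and for families in \cite{VZ,PP,SYZ} address a different question, in which the local system is kept fixed. Here it is the local system that is allowed to vary.

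\section{Preliminaries}

Manifolds are connected, and $n$ denotes the complex dimension. We write $T$ and $\Omega$ for the holomorphic tangent and cotangent bundles.

\subsection{Projective special K\"ahler manifolds}

We use the Hodge-theoretic form of the definition. For its equivalence with the definition by cones used in \cite{CH}, see \cite[Section 4]{F}.

\begin{definition}
A \textsf{projective special K\"ahler manifold} is a complex manifold $X$ with a polarized real variation of Hodge structure $V=V^3\oplus V^2\oplus V^1\oplus V^0$ of weight three, such that $L:=V^3$ is a line bundle and the Higgs field $\theta$ induces an isomorphism $T\otimes L\to V^2$. Its metric $g$ is the one for which this map is an isometry. Its \textsf{monodromy} is the holonomy $\rho:\pi_1(X)\to\Sp(2n+2,\R)$ of the flat connection $D$ of $V$.
\end{definition}

By means of the symplectic form, the Higgs bundle is
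\begin{equation}\label{higgs}
L\oplus (T\otimes L)\oplus(\Omega\otimes L^{-1})\oplus L^{-1},\qquad
\theta_v1=v,\quad \theta_vw=C(v,w,\cdot),\quad \theta_v\xi=\xi(v).
\end{equation}
Here $1$ is a local frame of $L$, and $C\in H^0(X,S^3\Omega\otimes L^{-2})$ is the \textsf{cubic form}. We put $C_v=C(v,\cdot,\cdot)$ and call $K=\{v\in T\mid C_v=0\}$ the \textsf{kernel} of $C$.

We have $D=\nabla+\theta+\theta^*$, where $\nabla=\partial+\dbar$ is the Chern connection. The flatness of $D$ means the following. The metric $g$ is K\"ahler, the curvature form of $L$ is the K\"ahler form $\omega$, the tensor $\nabla C$ is totally symmetric, and in a unitary frame
\begin{equation}\label{curv}
R_{p\bar qa\bar b}=-\delta_{pq}\delta_{ab}-\delta_{pb}\delta_{aq}+\sum_e C_{pae}\overline{C_{qbe}}.
\end{equation}
In particular
\begin{equation}\label{ric}
Ric=-(n+1)g+M,\qquad M_{a\bar b}=\sum_{p,e}C_{ape}\overline{C_{bpe}}.
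\end{equation}
The $(1,1)$-form $\varepsilon$ associated with $M$ is closed by \eqref{ric}. It is semipositive and its kernel is $K$. In the notation of \cite{CH} we have $g=2\bar g$ and $M=\frac14\bar{\mathcal B}$.

\begin{example}\label{models}
The ball $\C H^n$ has $C=0$. The symmetric space
\[
\mathcal P_n=\C H^1\times \mathrm{SO}_0(2,n-1)/(\mathrm{SO}(2)\times\mathrm{SO}(n-1))
\]
is projective special K\"ahler \cite{FVP}. In a suitable unitary frame, the only non-zero components of its cubic form are $C_{1jj}=1$ for $j\ge2$, up to permutation. Thus $M=\mathrm{diag}(n-1,2,\dots,2)$.
\end{example}

\subsection{The adjoint local system}\label{adjoint}

Let $\g=\mathfrak{sp}(V)=\bigoplus_{p=-3}^3\g^p$, where $\g^pV^q\subset V^{p+q}$. We consider the complexes
\[
\mathcal K^p:\quad \g^p\longrightarrow\g^{p-1}\otimes\Omega^1\longrightarrow\g^{p-2}\otimes\Omega^2\longrightarrow\cdots
\]
with differential $[\theta,\cdot]$. Their Dolbeault resolutions have differential $D''=\dbar+\theta$, and we put $D'=\partial+\theta^*$.

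Suppose that $X$ is compact. We use the following facts from Deligne's Hodge theory with coefficients, see \cite[Section 2]{Z} and \cite[Sections 1--2]{S2}.
\begin{itemize}
\item $H^k(X,\g)=\bigoplus_p\HH^k(\mathcal K^p)$. The bracket is additive in $p$, and conjugation exchanges $p$ and $k-p$.
\item Harmonic forms are $D'$-closed and $D''$-closed, and the $D'D''$-lemma holds.
\item If $0\neq\eta\in\HH^1(\mathcal K^p)$, then $\int_X\tr(\eta\wedge\bar\eta)\wedge\omega^{n-1}\ne0$.
\item A polarized variation of Hodge structure on a compact K\"ahler manifold is semisimple, and its flat endomorphisms commute with $\theta$ and $\theta^*$. Hence every flat subbundle is invariant under $\theta$ and $\theta^*$.
\end{itemize}

Let $J\in\g^0$ be equal to $1$ on $V^3\oplus V^2$ and to $-1$ on $V^1\oplus V^0$. Then $[\theta,J]=2C$, so
\[
\mathcal K^\flat:\quad \mathcal O\cdot J\longrightarrow S^3\Omega\otimes L^{-2}
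\]
is a differential graded Lie subalgebra of $\mathcal K^0$.

\begin{lemma}\label{low}
We have $\mathcal K^{-3}=L^{-2}$, the complex $\mathcal K^{-2}$ is exact, $\mathcal K^{-1}$ is quasi-isomorphic to $T$, and $\mathcal K^\flat\subset\mathcal K^0$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
From $\g\cong S^2V$ we get
\[
\g^{-3}=L^{-2},\quad \g^{-2}=\Omega\otimes L^{-2},\quad \g^{-1}=T\oplus(S^2\Omega\otimes L^{-2}),\quad \g^0=\mathcal O\oplus\End T.
\]
By \eqref{higgs}, the terms containing $L^{-2}$ form subcomplexes. For $p=-2,-1,0$ these are the Koszul complexes
\[
\Omega\to\Omega^1,\qquad S^2\Omega\to\Omega\otimes\Omega^1\to\Omega^2,\qquad S^2\Omega\otimes\Omega^1\to\Omega\otimes\Omega^2\to\Omega^3,
\]
tensored with $L^{-2}$. The first two are exact and the third resolves $S^3\Omega\otimes L^{-2}$. The quotient complexes are $0$, $T$ and $\mathcal O\oplus\End T\to T\otimes\Omega^1$. The last map is surjective with kernel $\mathcal O\cdot J$.
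\end{proof}

\subsection{Cubic forms without kernel}

An element of $\g^1$ is a pair $x=(\lambda,u)$, where $\lambda:V^2\to V^3$ and $u:V^1\to V^2$ is symmetric. Thus $\lambda\in\Omega$ and $u\in S^2T\otimes L^2$. We have
\begin{equation}\label{bracket}
[\theta_v,x]\,1=-\lambda(v)\,1,\qquad [\theta_v,x]\,w=\lambda(w)v-u\,C(v,w,\cdot).
\end{equation}

\begin{lemma}\label{K1}
At a point where $K=0$, the complex $\mathcal K^1$ is exact in degrees $0$ and $1$.
\end{lemma}

\begin{proof}
The map $c:S^2T\to T^*$ defined by $C$ is surjective. So exactness in degree $0$ follows from \eqref{bracket}.

Let $\beta\in\g^0\otimes\Omega^1$ satisfy $[\theta_v,\beta_w]=[\theta_w,\beta_v]$. After subtracting some $[\theta,(\lambda,0)]$, we may assume that $\beta$ vanishes on $V^3$. On $V^3$ the equation then says that $B(v,w):=\beta_vw$ is symmetric. On $V^2$ it says that
\[
F(w,y,v,z):=C(B(w,y),v,z)-C(B(v,z),w,y)
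\]
is skew in $y,z$. As $F$ is symmetric in $w,y$, it vanishes. Hence $\langle c(q'),Bq\rangle=\langle c(q),Bq'\rangle$ for all $q,q'\in S^2T$. It follows that $B=-u\circ c$ with $u$ symmetric, that is, $\beta=[\theta,(0,u)]$.
\end{proof}

We call $X$ \textsf{algebraic} if it is quasi-projective and the local monodromies of $V$ at infinity are quasi-unipotent. A compact $X$ is algebraic, because $L$ is ample.

\begin{lemma}\label{irred}
If $X$ is algebraic and $K=0$ at some point, then $\rho$ is irreducible over $\C$.
\end{lemma}

\begin{proof}
The local system is semisimple, and the Hodge components of a flat endomorphism are flat \cite{Sch}. So they commute with $\theta$. At the given point, $L$ generates $V$ under $\theta$. Therefore the component of degree zero is a scalar, and the components of positive degree, which kill $L$, are zero. Those of negative degree vanish by conjugation.
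\end{proof}

\section{The Ricci curvature in the complete case}

Let $\mu$ be the largest eigenvalue of $M$. At a given point, choose a unitary frame such that $M=\mathrm{diag}(\mu,M')$, and let $A$ be the symmetric matrix $(C_{1ab})$. Then $\tr AA^*=\mu$. Extend the first frame vector by parallel transport along radial geodesics, and put $\varphi=M_{1\bar1}$. The function $\varphi$ is smooth and satisfies $\varphi\le\mu$, with equality at the given point. We write $\Delta f=\sum_pf_{p\bar p}$.

\begin{lemma}\label{bochner}
We have
\begin{equation}\label{b0}
\Delta|C|^2=|\nabla C|^2+3\tr M^2-(n+3)|C|^2,
\end{equation}
and at the given point
\begin{align}
\varphi_{1\bar1}&\ge(\mu-2)(AA^*)_{11}+2\tr(AA^*)^2-2\mu,\label{b1}\\
\Delta\varphi&\ge\mu^2+2\tr(MAA^*)-(n+3)\mu.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
Since $C$ is holomorphic, the Ricci identity gives, for each $p$,
\[
\nabla_{\bar p}\nabla_pC_{abc}=\sum_d\left(R_{p\bar pa\bar d}C_{dbc}+R_{p\bar pb\bar d}C_{adc}+R_{p\bar pc\bar d}C_{abd}\right)+2C_{abc}.
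\]
Summing over $p$ and using \eqref{ric}, we obtain \eqref{b0}. Moreover
\[
\varphi_{p\bar p}=\sum_{b,c}|\nabla_pC_{1bc}|^2+\mathrm{Re}\sum_{b,c}(\nabla_{\bar p}\nabla_pC_{1bc})\,\overline{C_{1bc}}.
\]
Summing over $p$ gives \eqref{b2}. For $p=1$, equation \eqref{curv} reads $R_{1\bar1a\bar d}=-\delta_{ad}-\delta_{1a}\delta_{1d}+(AA^*)_{ad}$, and this gives \eqref{b1}.
\end{proof}

\begin{lemma}\label{algebra}
If $m:=n-1\ge5$, then $\tr(MAA^*)\ge2\mu^2/m$. If equality holds and $\mu=m$, then $C$ is unitarily equivalent to the cubic form of $\mathcal P_n$.
\end{lemma}

\begin{proof}
Write $A=\begin{pmatrix}a&b^t\\ b&B\end{pmatrix}$ with $B$ of size $m$, and put $P=bb^*$ and $H=BB^*$. Then $\mu=|a|^2+2|b|^2+\tr H$ and
\[
M'=P+2H+M'',\qquad M''_{j\bar k}=\sum_{r,s\ge2}C_{jrs}\overline{C_{krs}}.
\]
The diagonal blocks of $AA^*$ are $|a|^2+|b|^2$ and $P+H$. Since $M''\ge0$, we have
\begin{align*}
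\tr(MAA^*)&\ge\mu(|a|^2+|b|^2)+\tr\big((P+2H)(P+H)\big)\\
&=\mu(|a|^2+|b|^2)+2\tr\left(H+\tfrac34P\right)^2-\tfrac18|b|^4\\
&\ge\mu(|a|^2+|b|^2)+\tfrac2m(\mu-w)^2-\tfrac18|b|^4,
\end{align*}
where $w=|a|^2+\frac54|b|^2$. Therefore
\[
\tr(MAA^*)-\frac{2\mu^2}m\ge\Big(1-\frac4m\Big)\mu|a|^2+\Big(1-\frac5m\Big)\mu|b|^2+\frac{2w^2}m-\frac{|b|^4}8.
\]
By $\mu\ge2|b|^2$ and $w\ge\frac54|b|^2$, the right-hand side is at least
\[
\Big(1-\frac4m\Big)\mu|a|^2+\frac{15m-55}{8m}|b|^4\ge0.
\]
In the case of equality with $\mu=m$, we get successively $a=0$ and $b=0$, then $H=\mathrm{Id}$, and then $M''=0$. Finally, the symmetric unitary matrix $B$ becomes the identity after a unitary change of frame.
\end{proof}

\begin{theorem}\label{ricci}
Let $X$ be a complete projective special K\"ahler manifold.\\
(1) If $n\ge2$, then $Ric\le-g$.\\
(2) If $n\ge6$, then $Ric\le-2g$. Moreover $Ric<-2g$ at every point, unless the universal cover of $X$ is $\mathcal P_n$.
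\end{theorem}

\begin{proof}
We begin as in \cite{L1,L2}. By \eqref{b0} we have $\Delta|C|^2\ge\frac3n|C|^4-(n+3)|C|^2$, and $Ric\ge-(n+1)g$. The maximum principle of Cheng and Yau \cite{CY} shows that $|C|$ is bounded. Hence the curvature is bounded.

Let $r$ be the distance from a fixed point and let $\delta>0$. The function $\mu-\delta\sqrt{1+r^2}$ attains its maximum at some point $x_\delta$, and $\mu(x_\delta)\to\mu_0:=\sup\mu$ as $\delta\to0$. Let $\varphi$ be the function constructed at $x_\delta$. By Hessian comparison, with Calabi's support functions at cut points \cite{Ca}, the Hessian of $\varphi$ at $x_\delta$ is at most $c\,\delta g$, where $c$ does not depend on $\delta$.

Suppose that $\mu_0>n\ge2$. Since $\tr(AA^*)^2\ge\mu^2/n$, inequality \eqref{b1} gives $0\ge2\mu_0(\mu_0-n)/n$ in the limit. This is a contradiction, and (1) follows from \eqref{ric}.

Let $m=n-1\ge5$. By \eqref{b2} and Lemma \ref{algebra}, at any point we have
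\begin{equation}\label{key}
\Delta\varphi\ge\frac{m+4}m\,\mu(\mu-m).
\end{equation}
The same limit gives $\mu\le m$, that is, $Ric\le-2g$.

By \eqref{key}, the non-negative function $m-\mu$ satisfies $\Delta(m-\mu)\le(m+4)(m-\mu)$ in the barrier sense. If it has a zero, it vanishes identically by the strong maximum principle \cite{Ca}. Then each $\varphi$ has a local maximum at its base point, so equality holds in Lemma \ref{algebra} everywhere. Thus $|C|^2=3m$ and $\tr M^2=m^2+4m$, and \eqref{b0} yields $\nabla C=0$. By \eqref{curv}, $X$ is locally symmetric and has the curvature tensor of $\mathcal P_n$.
\end{proof}

By Example \ref{models}, the bound (1) is attained for $n=2$ and the bound (2) for every $n\ge6$.

\begin{corollary}\label{cv}
If $X$ is compact, $n\ge6$ and $X$ is not covered by $\mathcal P_n$, then $H^1(X,T)=0$.
\end{corollary}

\begin{proof}
We argue as in \cite{CV}. Let $\nu$ be a harmonic $T$-valued $(0,1)$-form with components $\nu^{pa}=\nu_{\bar p}^a$. The Bochner--Kodaira--Nakano identity gives
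\[
0\ge\int_X\Big(\sum R_{p\bar qa\bar b}\,\nu^{pa}\overline{\nu^{qb}}-\sum Ric_{a\bar b}\,\nu^{pa}\overline{\nu^{pb}}\Big)\,\omega^n.
\]
The first sum is at least $-2|\nu|^2$ by \eqref{curv}. Since $Ric<-2g$, we get $\nu=0$.
\end{proof}

\section{Rigidity in the compact case}

In this section $X$ is a compact projective special K\"ahler manifold with $C\not\equiv0$.

\subsection{The kernel of the cubic form}

\begin{lemma}\label{nokernel}
The Zariski open set $X_0=\{K=0\}$ is not empty.
\end{lemma}

\begin{proof}
Let $r\ge1$ be the maximal rank of $M$ and suppose that $r<n$. Let $f$ be the $r$-th elementary symmetric function of the eigenvalues of $M$. It is smooth and non-negative on $X$, so $|df|^2\le cf$ for a constant $c$.

On $U=\{f>0\}$ the kernel $K$ is a holomorphic subbundle. For sections $k,k'$ of $K$, the symmetry of $\nabla C$ gives
\[
C(\nabla_kk',y,z)=-(\nabla_kC)(k',y,z)=-(\nabla_yC)(k',k,z)=0.
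\]
So $K$ is a totally geodesic foliation. By \eqref{curv}, the quotient metric on $\det(T/K)$ has curvature $-r|k|^2$ in the direction $k\in K$. The closed form $\varepsilon$ defines a second metric on $\det(T/K)$, which is flat along the leaves, and $f$ is the ratio of the second metric to the first. Hence
\[
(\partial\dbar\log f)(k,\bar k)=-r|k|^2 .
\]
For $\delta>0$, the form $i\partial\dbar\log(f+\delta)\wedge\varepsilon^r\wedge\omega^{n-r-1}$ is exact and vanishes outside $U$. Wedging a $(1,1)$-form with $\varepsilon^r\wedge\omega^{n-r-1}$ gives a constant multiple of $f\omega^n$ times its trace on $K$. Therefore
\[
r(n-r)\int_U\frac{f^2}{f+\delta}\,\omega^n=\int_U\frac{\delta\,\big|\partial f|_K\big|^2}{(f+\delta)^2}\,\omega^n.
\]
The integrand on the right is at most $c/4$ and tends to zero pointwise as $\delta\to0$. Thus $\int_Uf\omega^n=0$, a contradiction.
\end{proof}

Let $\zeta=\beta+\gamma$ be a harmonic form representing a class in $\HH^1(\mathcal K^1)$. Here $\beta$ is a $(1,0)$-form with values in $\g^0$ and $\gamma$ is a $(0,1)$-form with values in $\g^1$. From $D''\zeta=0$ and $D'\zeta=0$ we have
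\begin{equation}\label{harm}
[\theta,\beta]=0,\qquad\dbar\beta+[\theta,\gamma]=0,\qquad\dbar\gamma=0,\qquad\partial\beta=0.
\end{equation}

\begin{lemma}\label{primitive}
On $X_0$ there is a smooth section $x=(\lambda,u)$ of $\g^1$ with $\zeta=D''x$ and
\begin{equation}\label{second}
[\theta_v,\nabla_wx]=[\theta_w,\nabla_vx]\qquad(v,w\in T).
\end{equation}
The form $\lambda$ extends smoothly to $X$. Near each point of $X$, the section $u$ is the sum of a smooth section and a meromorphic section $u_0$, such that $u_0\circ C_v$ is holomorphic for every holomorphic vector field $v$.
\end{lemma}

\begin{proof}
By Lemma \ref{K1} there is a unique $x$ on $X_0$ with $\beta=[\theta,x]$. The second equation of \eqref{harm} gives $[\theta,\gamma-\dbar x]=0$, so $\gamma=\dbar x$. Equation \eqref{second} follows from $\partial\beta=0$ and $\partial\theta=0$. By \eqref{bracket}, $-\lambda$ is a component of $\beta$.

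Locally on $X$ we can write $\gamma=\dbar y$ with $y$ smooth. Then $[\theta,x-y]=\beta-[\theta,y]$ is holomorphic across $X\setminus X_0$. So $x-y$ is meromorphic by Cramer's rule, and the last assertion follows from \eqref{bracket}.
\end{proof}

The next lemma shows that certain polar divisors of $u$ cannot move.

\begin{lemma}\label{flatline}
Let $n\ge3$ and let $Y\subset X$ be a prime divisor. Suppose that near a smooth point of $Y$ there are a local equation $s$ of $Y$, a holomorphic vector field $k$ which is transversal to $Y$ and spans $K$ along $Y$, and an integer $m\ge1$, such that
\[
C_k=s^mQ,\qquad u=bs^{-m}\,k\otimes k+(\text{smooth}).
\]
Here $b$ and $Q$ are holomorphic, and we assume that $b\,Q(k,\cdot)$ does not vanish identically along $Y$. Let $f:\tilde Y\to Y\subset X$ be a projective resolution. Then every global section of the normal sheaf $f^*T/T\tilde Y$ vanishes at the general point.
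\end{lemma}

\begin{proof}
Apply \eqref{second} to $k\in V^2$. By \eqref{bracket},
\begin{equation}\label{applied}
s^m(\nabla_vu)\,Q(w,\cdot)-s^m(\nabla_wu)\,Q(v,\cdot)=(\nabla_v\lambda)(k)\,w-(\nabla_w\lambda)(k)\,v.
\end{equation}
The right-hand side is smooth. The only possibly unbounded term on the left is
\[
-\frac{mb}s\big(ds(v)Q(w,k)-ds(w)Q(v,k)\big)k.
\]
Hence $Q(k,\cdot)$ is a multiple of $ds$ along $Y$. So $Q(k,v)=0$ for $v\in TY$, and $bQ(k,k)\ne0$ at a general point of $Y$. Now reduce \eqref{applied} modulo $k$, restrict it to $Y$, and take $w=k$ and $v\in TY$. We obtain $bQ(k,k)\nabla_vk\equiv-(\nabla_k\lambda)(k)\,v$. Thus there is a function $\kappa$ such that
\begin{equation}\label{umbilic}
\nabla_vk\equiv\kappa v\mod k\qquad(v\in TY).
\end{equation}

We next construct a flat line bundle. Let $Y_0\subset Y$ be the connected Zariski open set on which $Y$ is smooth and $K$ is a transversal line. Over $Y_0$, the bundle $\Pi=L\oplus(K\otimes L)$ is a holomorphic subbundle of the flat bundle $(V,D)$. For $v\in TY$ we have $D_v1\equiv v$ modulo $\Pi$. By \eqref{umbilic} and $\theta_vk=0$ we also have $D_vk\equiv\kappa v$. So the second fundamental form $\Pi\to\Omega_Y\otimes V/\Pi$ has rank one on an open set, and hence on all of $Y_0$. Its kernel is a holomorphic line bundle $E$, spanned by a vector of the form $k-\kappa1$.

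Let $e$ be a holomorphic frame of $E$ and write $De=\alpha\otimes e+\alpha'\otimes1$. Reducing $D^2e=0$ modulo $\Pi$ gives $\alpha'(v)w=\alpha'(w)v$ for $v,w\in TY$. Since $\dim Y\ge2$, we get $\alpha'=0$. So $E$ is flat, and it extends to a flat subbundle of $f^*V$ over $\tilde Y$.

By Section \ref{adjoint}, $E$ is invariant under the nilpotent operators $\theta_v$ and $\theta_v^*$ for $v\in T\tilde Y$. So it is killed by them. From $\theta_v(k-\kappa1)=-\kappa v$ we get $\kappa=0$, that is, $E\subset f^*V^2$. Its conjugate $\bar E$ is then a flat, and therefore holomorphic, line subbundle of $f^*V^1=f^*(\Omega\otimes L^{-1})$. Since $\theta_v\bar E=0$, it annihilates $T\tilde Y$. We obtain a homomorphism
\[
f^*T/T\tilde Y\longrightarrow\bar E^{-1}\otimes f^*L^{-1},
\]
which is an isomorphism at the general point. As $\bar E$ is flat and $L$ is ample, the target has negative degree with respect to $f^*\omega^{n-2}$. So it has no non-zero section.
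\end{proof}

\subsection{Deformations with fixed complex structure}

Consider the pairs $(L',[C'])$, where $L'$ lies in the same component of $\mathrm{Pic}(X)$ as $L$ and $[C']\in\mathbb PH^0(S^3\Omega\otimes L'^{-2})$. They form a projective scheme $P$, the relative linear system over this component. Its Zariski tangent space at $(L,[C])$ is $\HH^1(\mathcal K^\flat)=\HH^1(\mathcal K^0)$.

Each point of $P$ defines a symplectic Higgs bundle by \eqref{higgs}, and its rational Chern classes vanish. The Higgs bundle of $(L,[C])$ is stable by Lemmas \ref{irred} and \ref{nokernel}, and stability is an open condition. By Simpson's theorem \cite{S1,S2}, a stable system of Hodge bundles with vanishing Chern classes comes from a polarized complex variation of Hodge structure, whose Hodge metric is unique up to a constant. If we normalize this metric so that the symplectic form is an isometry $V\to V^*$, the two together define a flat real structure. Hence all points of $P$ near $(L,[C])$ come from projective special K\"ahler structures, and each of them determines its metric $g$.

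\begin{proposition}\label{isolated}
If $n\ge3$, then $(L,[C])$ is an isolated point of $P$.
\end{proposition}

\begin{proof}
Otherwise there is an immersed disc $\mathbb D\to P$ which consists of projective special K\"ahler structures $(L_t,C_t)$, $t\in\mathbb D$. Let $Z\subset X\times\mathbb D$ be the analytic set on which $C_t$ has a non-zero kernel. By Lemma \ref{nokernel} it contains no fibre $X\times\{t\}$.

\emph{Step 1: choice of $t$.} Call a point of $Z$ good if the following holds near it: $Z$ is a smooth hypersurface $\{s=0\}$, the map $Z\to\mathbb D$ is a submersion, and the ideals of minors of $v\mapsto (C_t)_v$ are generated by powers of $s$. The remaining points form an analytic set of codimension at least two in $X\times\mathbb D$. Near a good point, the Smith normal form provides a holomorphic frame $k_1,\dots,k_n$ of $T$, depending on $t$, such that
\begin{equation}\label{smith}
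C_t(k_i,\cdot,\cdot)=s^{m_i}Q_i,\qquad m_1\ge\dots\ge m_n\ge0,
\end{equation}
where the $Q_i$ are pointwise linearly independent.

After shrinking $\mathbb D$, choose a projective resolution $\tilde Z$ of the divisorial part of $Z$. Fix a regular value $t$ of $\tilde Z\to\mathbb D$ such that the general point of every divisor in the fibre $Z_t$ is good. From now on all metric notions refer to the structure $(L_t,C_t)$, and we write $C=C_t$.

\emph{Step 2: a pole.} The Kodaira--Spencer class at $t$ is non-zero. It is represented by a form $\eta=aJ+C'$, where $a$ is a $(0,1)$-form and locally $C'=\partial_tC+hC$ with a smooth function $h$. Let $\zeta$ be the harmonic representative of the conjugate class, and take $x=(\lambda,u)$ from Lemma \ref{primitive}. On $X_0$ we have
\[
\tr(\eta\wedge\zeta)=-\dbar\sigma,\qquad\text{where }\sigma=\tr(\eta\,x),\quad\sigma(v)=\tr(u\circ C'_v).
\]
Since $\int_X\tr(\eta\wedge\zeta)\wedge\omega^{n-1}\ne0$, the form $\sigma$ does not extend smoothly to $X$. By Lemma \ref{primitive}, it differs locally by a smooth form from the meromorphic form $\sigma_0(v)=\tr(u_0\circ(\partial_tC)_v)$. Hence $\sigma_0$ has a pole along some prime divisor $Y\subset Z_t$.

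\emph{Step 3: the divisor moves.} Near a good point of $Y$ write $u_0=\sum u^{ij}k_i\otimes k_j$, and put $m_{ij}=\min(m_i,m_j)$. Since $u_0\circ C_v$ is holomorphic and $u_0$ is symmetric, \eqref{smith} shows that $s^{m_{ij}}u^{ij}$ is holomorphic. Also
\[
(\partial_tC)(k_i,k_j,\cdot)=\partial_t\big(C(k_i,k_j,\cdot)\big)-C(\partial_tk_i,k_j,\cdot)-C(k_i,\partial_tk_j,\cdot).
\]
The last two terms are divisible by $s^{m_{ij}}$. If $\partial_ts$ vanished along $Y$, the first term would be divisible by $s^{m_{ij}}$ as well, and $\sigma_0$ would have no pole. Hence $\partial_ts\not\equiv0$ on $Y$.

Let $\tilde Y$ be the component of the fibre $\tilde Z_t$ which resolves $Y$. The map $f:\tilde Y\to X$ belongs to a smooth family of maps $f_{t'}:\tilde Y_{t'}\to X$. By what we have just shown, the derivative of this family is a section of $f^*T/T\tilde Y$ which is non-zero at the general point.

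\emph{Step 4: the contradiction.} The images of the maps $f_{t'}$ sweep out an open set. So one of them is a divisor which meets $X_0$, where $\varepsilon>0$. Since $\varepsilon$ is closed and semipositive,
\[
\int_Y\varepsilon^{n-1}=\int_{\tilde Y_{t'}}f_{t'}^*\varepsilon^{n-1}>0.
\]
Therefore $K\cap TY=0$ at a general point of $Y$. This means that $m_2=\dots=m_n=0$ and that $k=k_1$ is transversal to $Y$. Put $m=m_1$, $Q=Q_1$ and $b=s^mu^{11}$. Then $u-bs^{-m}k\otimes k$ is smooth, and Step 3 gives
\[
\sigma_0=\frac{m\,\partial_ts}{s}\,b\,Q(k,\cdot)+(\text{holomorphic}).
\]
As $\sigma_0$ has a pole, $b\,Q(k,\cdot)\not\equiv0$ along $Y$. Now Lemma \ref{flatline} contradicts Step 3.
\end{proof}

\begin{theorem}\label{fixed}
A compact complex manifold of dimension $n\ge3$ carries at most finitely many projective special K\"ahler metrics.
\end{theorem}

\begin{proof}
A metric with $C\equiv0$ satisfies $Ric=-(n+1)g$, so it is unique. In general, Theorem \ref{ricci} shows that $K_X\otimes L^{-1}$ is semipositive. Thus $L$ and $K_X$ are ample and $L\cdot K_X^{n-1}\le K_X^n$. Hence $L$ lies in finitely many components of $\mathrm{Pic}(X)$. Each of the corresponding projective schemes $P$ has finitely many isolated points.
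\end{proof}

\subsection{The case $n\ge6$}

We recall the integrality theorem of Klevdal and Patrikis \cite[Theorem 1.2]{KP}, which extends that of Esnault and Groechenig \cite{EG}. We need the following special case.

\begin{theorem}[\cite{KP}]\label{kp}
Let $X$ be a smooth quasi-projective variety, and let $\rho:\pi_1(X)\to\Sp(2N,\C)$ be irreducible with quasi-unipotent local monodromies at infinity. If $H^1(X,\g)=0$ for the adjoint local system $\g$, then $\rho$ is conjugate to a representation into $\Sp(2N,\mathcal O_F)$, where $\mathcal O_F$ is the ring of integers of a number field $F$.
\end{theorem}

(In \cite{KP} only the intersection cohomology in degree one is required to vanish. It is a subspace of $H^1(X,\g)$.) We can now prove the main theorem.

\begin{theorem}\label{main}
Let $X$ be a compact projective special K\"ahler manifold of dimension $n\ge6$ whose universal cover is neither $\C H^n$ nor $\mathcal P_n$.\\
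(1) $H^1(X,T)=0$, and $X$ is a projective variety defined over a number field.\\
(2) The monodromy $\rho$ is locally rigid: every representation $\pi_1(X)\to\Sp(2n+2,\C)$ near $\rho$ is conjugate to $\rho$. After a conjugation in $\Sp(2n+2,\R)$, the matrix entries of $\rho$ lie in a number field.\\
(3) $\dim H^1(X,\g)\le b_1(X)$. If $b_1(X)=0$, or if $X\setminus X_0$ contains no divisor, then $H^1(X,\g)=0$ and $\rho$ is conjugate in $\Sp(2n+2,\C)$ to a representation into some $\Sp(2n+2,\mathcal O_F)$.
\end{theorem}

\begin{proof}
The hypothesis implies $C\not\equiv0$. By Corollary \ref{cv} we have $H^1(X,T)=0$, and $K_X$ is ample. So the pluricanonical embeddings of $X$ form an open subset of a Hilbert scheme, and this subset contains a point defined over $\bar{\mathbb Q}$. This proves (1).

By Kodaira's vanishing theorem $H^1(X,L^{-2})=0$. Thus Lemma \ref{low} gives $\HH^1(\mathcal K^p)=0$ for $p\le-1$, and by conjugation also for $p\ge2$. Hence
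\begin{equation}\label{H1}
H^1(X,\g)=\HH^1(\mathcal K^0)\oplus\overline{\HH^1(\mathcal K^0)}.
\end{equation}

By \cite{GM}, the germ of $\Hom(\pi_1(X),\Sp(2n+2,\C))$ at $\rho$ is isomorphic to the germ of the cone of cocycles whose class $\xi\in H^1(X,\g)$ satisfies $[\xi,\xi]=0$ in $H^2(X,\g)$. Suppose that $\rho$ is not locally rigid. Then there is such a class $\xi\ne0$. For reasons of type, both components of $\xi$ in \eqref{H1} have square zero. After a conjugation if necessary, we find a harmonic form $\eta_1\neq0$ in $\HH^1(\mathcal K^0)$ such that $[\eta_1,\eta_1]$ is $D''$-exact.

By the $D'D''$-lemma we can solve
\[
D''\eta_j=-\frac12\sum_{i=1}^{j-1}[\eta_i,\eta_{j-i}]\qquad(j\ge2)
\]
recursively in the Dolbeault complex of $\mathcal K^0$, with $\eta_j$ in the image of $D'$. Indeed, the right-hand side is $D''$-exact and $D'$-closed for $j=2$, and it is $D''$-closed and $D'$-exact for $j\ge3$. So $\sum t^j\eta_j$ is a formal solution of the Maurer--Cartan equation. By Lemma \ref{low}, it is gauge equivalent to a solution in $\mathcal K^\flat$. The latter is a formal arc in $P$ through $(L,[C])$ with non-zero tangent vector. Then $P$ has positive dimension at this point, which contradicts Proposition \ref{isolated}.

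So the complex orbit of $\rho$ is open. Consequently its real orbit is open in $\Hom(\pi_1(X),\Sp(2n+2,\R))$, where the points with algebraic coordinates are dense. This proves (2).

Proposition \ref{isolated} also shows that $H^0(S^3\Omega\otimes L^{-2})=\C\cdot C$. Hence $\HH^1(\mathcal K^\flat)$ injects into $H^1(X,\mathcal O)$, and \eqref{H1} gives the inequality in (3). If $X\setminus X_0$ contains no divisor, then the section $x$ of Lemma \ref{primitive} is smooth on $X$ by Hartogs' theorem, so $\HH^1(\mathcal K^1)=0$. The last assertion follows from Lemma \ref{irred} and Theorem \ref{kp}.
\end{proof}

\begin{corollary}\label{wang}
Let $n\ge6$ and $v>0$. Up to holomorphic isometry, there are only finitely many compact projective special K\"ahler manifolds of dimension $n$ and volume at most $v$ which are not covered by $\mathcal P_n$.
\end{corollary}

\begin{proof}
By \eqref{ric} and Theorem \ref{ricci}, $K_X$ is ample and $K_X^n\le(n+1)^nL^n$ is bounded. So these manifolds are parametrized by finitely many Hilbert schemes \cite{KM}. By Corollary \ref{cv}, each of them fills an open subset. Hence there are finitely many up to biholomorphism, and we conclude by Theorem \ref{fixed}.
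\end{proof}

\begin{remark}\label{limits}
Both exceptions in Theorem \ref{main} are needed. For a quotient of $\mathcal P_n$ which is the product of a curve with another manifold, one can vary the hyperbolic structure of the curve. For a ball quotient with $b_1>0$, one can tensor $L$ with flat unitary line bundles. We do not know whether Theorem \ref{main} holds for $2\le n\le5$, or whether the integrality in (3) holds without further hypothesis. The theorem also does not decide whether compact examples which are not locally symmetric exist for $n\ge6$. It shows that any such example is isolated.
\end{remark}

\section{Rigidity and integrality in the quasi-projective case}

We now drop compactness and completeness. Let $C$ be a cubic form without kernel on a vector space $T$, and let $S$ be the symmetric algebra of $T$. By \eqref{higgs}, the space $A=\C\oplus T\oplus T^*\oplus\C$ is a cyclic graded $S$-module. So $A=S/I$, where $I$ is the apolar ideal of $C$.

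\begin{definition}
The cubic form $C$ has \textsf{property} (N) if it has no kernel and there is no non-zero $S$-linear map $I\to A$ of degree $\le-2$.
\end{definition}

\begin{lemma}\label{exact}
Property (N) is Zariski open. At a point where it holds, $\mathcal K^p$ is exact in degrees $0$ and $1$ for every $p\ge1$.
\end{lemma}

\begin{proof}
The complex $\End(A)\otimes\Lambda^\bullet T^*$ with differential $[\theta,\cdot]$ is obtained by applying $\Hom_S(\cdot,A)$ to the Koszul resolution $S\otimes\Lambda^\bullet T\otimes A$ of $A$. So its cohomology in degrees $0$ and $1$ is $A$ and $\mathrm{Ext}^1_S(A,A)=\Hom_S(I,A)$. Thus (N) is an exactness condition, which is open. The fibre of $\mathcal K^p$ is a direct summand of the part of internal degree $-p$. This proves the assertion for $p\ge2$, and the case $p=1$ is Lemma \ref{K1}.
\end{proof}

\begin{lemma}\label{N2}
Let $n\ge2$. If $C$ has no kernel and $I$ is generated by quadrics whose syzygies are generated by linear ones, then $C$ has property (N). The general cubic form in $n\ge5$ variables has property (N).
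\end{lemma}

\begin{proof}
A map of degree $\le-3$ kills the generators of $I$. A map of degree $-2$ sends them to constants. These constants satisfy the linear syzygies in $A_1=S_1$, so the map lifts to a map $I\to S$ of degree $-2$. But $\Hom_S(I,S)=S$, because $I$ has codimension at least two. Hence the map is zero.

The ideal of a general canonical curve of genus $n+2\ge7$ is generated by quadrics with linear syzygies \cite{V,Schr}. The quotient of its canonical ring by two general linear forms is a Gorenstein algebra with Hilbert function $(1,n,n,1)$ and the same Betti numbers. So it is the algebra $A$ of a cubic form with property (N). We conclude by openness.
\end{proof}

\begin{theorem}\label{qp}
Let $X$ be an algebraic projective special K\"ahler manifold whose cubic form has property (N) at one point. Then $H^1(X,\g)=0$. In particular $\rho$ is locally rigid, even if the local monodromies at infinity are allowed to vary. Moreover $\rho$ is conjugate in $\Sp(2n+2,\C)$ to a representation into $\Sp(2n+2,\mathcal O_F)$ for a number field $F$.
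\end{theorem}

\begin{proof}
Let $U\subset X$ be the set where (N) holds. Its complement is a proper analytic subset. So $\pi_1(U)\to\pi_1(X)$ is surjective, and $H^1(X,\g)\to H^1(U,\g)$ is injective.

Let $F^1$ be the first step of the Hodge filtration on the holomorphic de Rham complex of $\g$. Its graded pieces are the complexes $\mathcal K^p$ with $p\ge1$. By Lemma \ref{exact}, the cohomology sheaves of $F^1$ vanish on $U$ in degrees $0$ and $1$. Hence $\HH^1(U,F^1)=0$.

The space $H^1(X,\g)$ carries a real mixed Hodge structure with weights $\ge1$, whose Hodge filtration is induced from the logarithmic de Rham complex \cite{Sa}. Thus every class in $F^1H^1(X,\g)$ comes from $\HH^1(X,F^1)$. Such a class restricts to zero on $U$, and so it is zero. Therefore all Hodge types $(p,q)$ of $H^1(X,\g)$ have $p\le0$, and by conjugation $q\le0$. Since $p+q\ge1$, we get $H^1(X,\g)=0$. The last assertion follows from Lemma \ref{irred} and Theorem \ref{kp}.
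\end{proof}

The theorem produces an integral structure where only a real one was assumed. For families of Calabi--Yau threefolds integrality is known from the start, and its content is the rigidity.

\begin{example}
Let $X$ be the quasi-projective base of a family of smooth quintic threefolds whose Kodaira--Spencer map is everywhere bijective, so that $n=101$. By Griffiths' description, $A=\bigoplus_jR_{5j}$, where $R$ is the Jacobian ring of the quintic. This is the quotient of the fifth Veronese ring of $\C[z_0,\dots,z_4]$ by $25$ elements of degree one. Hence $I$ is generated by the Veronese quadrics
\[
q(f,f')=(yf)(zf')-(yf')(zf),
\]
where $y,z$ are linear forms and $f,f'$ are quartics. They satisfy
\[
(yf'')\,q(f,f')+(yf)\,q(f',f'')+(yf')\,q(f'',f)=0.
\]
For general choices, the elements $yf$, $yf'$, $yf''$ are linearly independent in $A_1$. So a map $I\to A$ of degree $-2$ kills the general generator, and hence all generators. Thus (N) holds. By Theorem \ref{qp}, the local system of third cohomology groups on $X$ has no non-trivial deformation in $\Sp(204,\C)$, not even to first order.
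\end{example}

\end{document}
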